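\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cone}{\mathcal C}
\newcommand{\HH}{\mathfrak H}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Embedding real-algebraic domains]{Embedding real-algebraic domains into bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
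We prove that a strictly pseudoconvex real-algebraic domain $D\subset\C^n$ is the preimage of a Siegel upper half-space under a rational embedding, provided its Segre varieties do not return to $\ov D$. Conversely, if the complexified boundary is nonsingular and the Segre variety of an interior point meets $D$, then no proper holomorphic map from $D$ into any bounded symmetric domain is smooth up to the boundary. This solves the embedding problem for a generic defining polynomial of each degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and let $r(z,\bar z)$ be a real-valued polynomial on $\C^n$. We say that a bounded domain $D$ is {\em defined by} $r$ if $r>0$ in $D$, while $r=0$ and $dr\ne0$ on $M:=\partial D$. The {\em Segre variety} of a point $w$ is
$$Q_w:=\{z\in\C^n: r(z,\bar w)=0\}.$$
If $r$ has degree $d$ in $z$, then $r(z,\eta)$ homogenizes to a form of bidegree $(d,d)$. Its zero set $\M\subset\PP^n\times\PP^n$ is the {\em complexification} of $M$. We call $r$ {\em nonsingular} if this form has no critical point on $\M$. By Bertini's theorem, this is the generic case in each degree. Finally, $\Sym_g$ denotes the space of complex symmetric $g\times g$ matrices and
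$$\HH_g:=\{Z\in\Sym_g:\Im Z>0\}$$
the Siegel upper half-space. Smooth means $C^\infty$, and bounded symmetric domains are taken in their Harish-Chandra realization.

The theorems of Webster \cite{W1}, Huang \cite{H}, Baouendi, Ebenfelt and Rothschild \cite{BER} and Zaitsev \cite{Z} show that holomorphic maps between real-algebraic submanifolds are algebraic under weak hypotheses. They leave open when such maps exist. The basic case asks which domains can be embedded, together with their boundaries, into a homogeneous model. Webster \cite{W2} embedded real-algebraic hypersurfaces into hyperquadrics of mixed signature, which are not pseudoconvex. Forn\ae ss \cite{Fo} embedded every strictly pseudoconvex domain into a convex domain depending on it. L\o w \cite{Lw} and Forstneri\v c \cite{F1} obtained embeddings into balls, but without smoothness at the boundary. Lempert \cite{L} embedded compact real-analytic strictly pseudoconvex hypersurfaces into the sphere of $\ell^2$.

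For finite-dimensional spheres, Catlin and D'Angelo \cite{CD} have a positive result for circle bundles whose metrics satisfy a global Cauchy--Schwarz inequality. Most other results are negative. Forstneri\v c \cite{F1} and Faran \cite{Fa} showed that a real-analytic hypersurface does not embed in general. Real-algebraic counterexamples were found by Huang and Zaitsev \cite{HZ} and by Ebenfelt and Son \cite{ES}. Compact strictly pseudoconvex ones were found by Huang and Xiao \cite{HX}, building on \cite{HLX}. See also \cite{PS} for the related failure of Hermitian sums of squares on algebraic boundaries.

Here we allow symmetric domains of arbitrary rank as targets. The problem is then governed by one condition on the Segre varieties.

\begin{Th}\label{main}
Let $D\subset\C^n$ be a strictly pseudoconvex domain defined by a polynomial $r$. Suppose that
\begin{equation}\tag{S}
Q_w\cap\ov D=\emptyset\ \text{ for } w\in D,\qquad Q_w\cap\ov D=\{w\}\ \text{ for } w\in M.
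\end{equation}
Then there are a polynomial $q$ without zeros on $\ov D$ and a closed algebraic embedding $Z$ of $X:=\C^n\setminus\{q=0\}$ into some $\Sym_g$ with the following properties:
\begin{enumerate}
\item $D=\{z\in X:\Im Z(z)>0\}$;
\item at every $z\in M$, the matrix $\Im Z(z)$ has corank one and $Z$ is transversal to $\partial\HH_g$.
\end{enumerate}
If $\ov D$ is polynomially convex, one can take $q=1$, so that $Z$ is polynomial.
\end{Th}

The Cayley transform $F=(Z-iI)(Z+iI)^{-1}$ is rational and holomorphic near $\ov D$. It embeds $D$ properly into the bounded symmetric domain $\{F\in\Sym_g:\|F\|<1\}$, where $\|\cdot\|$ is the operator norm. The next result shows that other targets and transcendental maps cannot remove the obstruction.

\begin{Th}\label{conv}
Let $D\subset\C^n$ be defined by a nonsingular polynomial $r$, and let $F$ be a holomorphic map from $D$ into a bounded symmetric domain $\Omega$. Suppose that $F$ extends smoothly to a nonempty open piece of $M$ and sends this piece into $\partial\Omega$. Then $Q_w\cap D=\emptyset$ for all $w\in D$.
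\end{Th}

Let $\mathcal D_d$ be the set of pairs $(r,D)$, where $r$ has degree at most $d$ in $z$ and $D$ is a strictly pseudoconvex domain defined by $r$. A polynomial close to $r$ defines a unique domain close to $D$. So $\mathcal D_d$ is a manifold, with the coefficients of $r$ as local coordinates.

\begin{Cor}\label{gen}
Consider the following properties of $(r,D)\in\mathcal D_d$:
\begin{enumerate}
\item[(a)] condition {\rm(S)} holds;
\item[(b)] $D$ has a rational embedding as in Theorem~{\rm\ref{main}};
\item[(c)] some proper holomorphic map from $D$ into a bounded symmetric domain is smooth on $\ov D$.
\end{enumerate}
These properties are equivalent on a dense open subset of $\mathcal D_d$. Moreover, an arbitrary pair satisfies {\rm(a)} if and only if all nearby pairs satisfy {\rm(b)}, and if and only if all nearby pairs satisfy {\rm(c)}.
\end{Cor}

Condition (S) says that a certain semialgebraic set is empty, so it can be decided by quantifier elimination. In each fixed degree it holds for all small perturbations of the ball. Already in degree $d=2$, some of these admit no smooth proper map into any ball (Example~\ref{noball}). Thus higher rank is essential in Theorem~\ref{main}. If the degree is allowed to grow, there are domains arbitrarily close to the ball that admit no smooth proper map into any bounded symmetric domain (Example~\ref{nosym}).

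We do not bound $g$. We also do not decide the embedding problem for an individual pair in the nowhere dense set left out by Corollary~\ref{gen}. For such a pair, either $r$ is singular or a Segre variety touches $\ov D$ at a second boundary point.

For irreducible $r$, Theorem~\ref{main} exhibits $r(z,\bar w)$ as a factor of $\det(Z(z)-\ov{Z(w)})$. It is therefore a complex analogue of the theorem of Kummer and Netzer \cite{KN} that strictly hyperbolic cones are spectrahedral, with (S) in the role of hyperbolicity. Determinantal representations of polynomials without zeros on a closed domain of the form $\{\|F\|<1\}$ were obtained in \cite{GKVW}. Neither result is used below.

The proof of Theorem~\ref{main} has two steps. In the first (Proposition~\ref{approx}) we use (S) to embed $M$ into a sphere up to a polynomial error that is small on a fixed complex polydisc. The integral kernels used here are of the kind familiar from \cite{CD}, and the contour shift is the usual one in analytic stationary phase \cite{Sj}. In general the error cannot be removed within spheres. The second step (Proposition~\ref{absorb}) removes it exactly by raising the rank. An explicit $5\times5$ matrix shows that Schur complements of pluriharmonic matrices can contain Hermitian squares of the wrong sign, at a cost that grows only polynomially with the degree.

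For Theorem~\ref{conv}, the algebraicity theorem of \cite{Z} is not available, because $\partial\Omega$ may contain complex discs and $F$ may be transcendental. We differentiate along Segre varieties, as in \cite{F2}, \cite{H} and \cite{Z}, and show that the linear relations so obtained are rational (Proposition~\ref{refl}). These relations propagate over the whole complexification. For spheres, the use of a returning Segre variety as an obstruction goes back to \cite{HZ} and \cite{HX}.

\section{Schur complements of pluriharmonic matrices}

Let $x=(x_1,\dots,x_N)$ be coordinates in $\C^N$ and put $|x|^2=\sum|x_j|^2$. We write $\Delta_R$ for the open polydisc of radius $R$ about the origin, in any dimension, and $\Delta=\Delta_1$. A {\em pluriharmonic polynomial} is the sum of a holomorphic and an antiholomorphic polynomial.

\begin{Def}
A real polynomial $s(x,\bar x)$ belongs to the class $\cone$ if there is a Hermitian matrix
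$$H=\begin{pmatrix}h&u^*\\u&A\end{pmatrix}$$
of pluriharmonic polynomials, with $h$ scalar, such that $A>0$ and $s=h-u^*A^{-1}u$ on $\ov\Delta$.
\end{Def}

\begin{Lemma}\label{cone}
The class $\cone$ is a convex cone. It contains all real pluriharmonic polynomials, and it contains $-|f|^2$ for every holomorphic polynomial $f$. Its elements are plurisuperharmonic in $\Delta$.
\end{Lemma}

\begin{proof}
To add two elements, add the entries $h$, concatenate the vectors $u$ and take the direct sum of the blocks $A$. The two kinds of examples are obtained with $A=1$, taking $u=0$ in the first case and $h=0$, $u=f$ in the second. Finally,
$$s=\min_y\big(h+2\Re(y^*u)+y^*Ay\big)$$
is a minimum of pluriharmonic functions.
\end{proof}

\begin{Lemma}\label{product}
If $f$ and $g$ are holomorphic polynomials with $|f|,|g|\le1$ on $\ov\Delta$, then
$$s:=|fg|^2-6|f|^2-6|g|^2\in\cone.$$
\end{Lemma}

\begin{proof}
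Put
$$H=\begin{pmatrix}
0&-6\bar g&-6f&\ov{fg}&0\\
-6g&6&2fg&-2\bar f&0\\
-6\bar f&2\ov{fg}&6&0&-2g\\
fg&-2f&0&1&0\\
0&0&-2\bar g&0&2
\end{pmatrix},\qquad
v=\begin{pmatrix}1\\g\\\bar f\\fg\\\ov{fg}\end{pmatrix}.$$
The matrix $H$ is Hermitian and each entry is holomorphic or antiholomorphic. Multiplication gives $Hv=(s,0,0,0,0)^t$. Hence $s=h-u^*A^{-1}u$ wherever the lower right $4\times4$ block $A$ is invertible. Eliminating the last two rows and columns of $A$ leaves
$$\begin{pmatrix}6-4|f|^2&2fg\\2\ov{fg}&6-2|g|^2\end{pmatrix}.$$
On $\ov\Delta$ this matrix has positive diagonal and determinant at least $2\cdot4-4>0$. So $A>0$ there.
\end{proof}

For a polynomial $\psi(x,y)$ on $\C^{2N}$ put $\|\psi\|:=\sup_{\Delta_2}|\psi|$. The norm of a real polynomial $\psi(x,\bar x)$ is the norm of its polarization $\psi(x,y)$.

\begin{Prop}\label{absorb}
There is a constant $C_N$, depending only on $N$, such that
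$$\psi-C_N\|\psi\|\,|x|^2\in\cone$$
for every real polynomial $\psi(x,\bar x)$, whatever its degree.
\end{Prop}

\begin{proof}
We claim that $|x^\alpha|^2-12^m|x|^2\in\cone$ whenever $1\le|\alpha|\le2^m$. For $|\alpha|=1$ this follows from Lemma~\ref{cone}. Otherwise write $\alpha=\beta+\gamma$ with $1\le|\beta|,|\gamma|\le2^{m-1}$. Then $|x^\alpha|^2-12^m|x|^2$ equals
$$\big(|x^\beta x^\gamma|^2-6|x^\beta|^2-6|x^\gamma|^2\big)+6\big(|x^\beta|^2-12^{m-1}|x|^2\big)+6\big(|x^\gamma|^2-12^{m-1}|x|^2\big),$$
and the claim follows from Lemma~\ref{product} by induction on $m$. Choosing the least possible $m$ and using $12<2^4$, we get
\begin{equation}\label{mon}
|x^\alpha|^2-12|\alpha|^4|x|^2\in\cone,\qquad\alpha\ne0.
\end{equation}

Up to a pluriharmonic polynomial, $\psi$ is the sum of the terms $\Re(c_{\alpha\beta}x^\alpha\bar x^\beta)$ with $\alpha,\beta\ne0$. By the Cauchy estimates, $|c_{\alpha\beta}|\le2^{-|\alpha|-|\beta|}\|\psi\|$. For $c=|c|e^{i\theta}$ we have
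$$\Re(cx^\alpha\bar x^\beta)=\tfrac12|c|\big(|x^\alpha|^2+|x^\beta|^2-|e^{i\theta}x^\alpha-x^\beta|^2\big).$$
By (\ref{mon}) and Lemma~\ref{cone}, the statement holds with
$$C_N=6\sum_{\alpha,\beta\ne0}\big(|\alpha|^4+|\beta|^4\big)2^{-|\alpha|-|\beta|}<\infty.\qedhere$$
\end{proof}

\section{Peak functions and rational convexity}\label{peak}

In \S\S\ref{peak}--\ref{constr}, $D$ is a strictly pseudoconvex domain defined by $r$, and $\rho(z):=r(z,\bar z)$. For $W\subset\C^n$ and a holomorphic function $f$ on $W$, we put $W^\dagger:=\{\bar w:w\in W\}$ and $f^\dagger(\eta):=\ov{f(\bar\eta)}$.

\begin{Lemma}\label{est}
There are constants $C,c,\delta>0$ such that
\begin{equation}\label{lower}
\Re r(z,\bar w)+C|r(z,\bar w)|^2\ge c|z-w|^2
\end{equation}
for all $z,w\in\ov D$ with $|z-w|\le\delta$. The same constants work for all nearby pairs in $\mathcal D_d$. If {\rm(S)} holds, then {\rm(\ref{lower})} holds for all $z,w\in\ov D$ after increasing $C$.
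\end{Lemma}

\begin{proof}
Put $v=z-w$ and $\mathcal L_w(v)=\sum\rho_{z_j\bar z_k}(w)v_j\bar v_k$. Taylor's formula gives
\begin{align*}
2\Re r(z,\bar w)&=\rho(z)+\rho(w)-\mathcal L_w(v)+O(|v|^3),\\
r(z,\bar w)&=\rho(w)+\partial\rho_w(v)+O(|v|^2).
\end{align*}
By strict pseudoconvexity there are $C_1,c_1>0$ with
$$-\mathcal L_w(v)+C_1|\partial\rho_w(v)|^2\ge c_1|v|^2$$
for $w$ near $M$. For such $w$ we obtain
$$2\Re r(z,\bar w)+3C_1|r(z,\bar w)|^2\ge\rho(z)+\rho(w)-3C_1\rho(w)^2+c_1|v|^2-O(|v|^3).$$
This proves (\ref{lower}) when $w\in\ov D$ is close to $M$ and $v$ is small. For the remaining $w\in D$ and small $v$, the quantity $\Re r(z,\bar w)$ has a positive lower bound. All these estimates are uniform under small changes of $r$. Under (S), $|r(z,\bar w)|$ has a positive lower bound on the compact set where $z,w\in\ov D$ and $|z-w|\ge\delta$. This gives the last statement.
\end{proof}

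From now until the end of \S\ref{constr} we assume (S). The left side of (\ref{lower}) equals $\Re\big(r\,\ov{(1+Cr)}\big)$, and $r(z,\bar z)\ge0$ on $\ov D$. Hence $1+Cr(z,\bar w)\ne0$ for all $z,w\in\ov D$. So
$$\ell(z,\eta):=-\frac{r(z,\eta)}{1+Cr(z,\eta)}$$
is holomorphic on $U\times U^\dagger$ for some neighborhood $U$ of $\ov D$. It vanishes on $\M$ and satisfies $\ov{\ell(z,\bar w)}=\ell(w,\bar z)$. With a new constant $c>0$,
\begin{equation}\label{ell}
\Re\ell(z,\bar w)\le-c|z-w|^2,\qquad z,w\in\ov D.
\end{equation}
Let $a$ lie on the outer normal at $\zeta\in M$, at a small distance $t>0$. Then $r(a,\bar\zeta)=O(t)$ and $\Re r(a,\bar\zeta)\le-c't$ with $c'>0$. After shrinking $U$ we therefore have:
\begin{equation}\label{sep}
\text{for each $a\in U\setminus\ov D$ there is $\zeta\in M$ with $\Re\ell(a,\bar\zeta)>0$.}
\end{equation}

\begin{Lemma}\label{convex}
There is a polynomial $q$ without zeros on $\ov D$ such that $\ov D$ is convex with respect to the regular functions on the affine variety $X=\C^n\setminus\{q=0\}$.
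\end{Lemma}

\begin{proof}
Fix a neighborhood $U'\Subset U$ of $\ov D$. For $\zeta\in M$ consider the rational function
$$\phi_\zeta=\frac{1+\ell(\cdot,\bar\zeta)}{1-\ell(\cdot,\bar\zeta)}=\frac{1+(C-1)r(\cdot,\bar\zeta)}{1+(C+1)r(\cdot,\bar\zeta)}.$$
By (\ref{ell}), the last denominator has no zeros on $\ov D$, and $|\phi_\zeta|\le1$ there. By (\ref{sep}), finitely many of the open sets $\{z\in U:\Re\ell(z,\bar\zeta)>0\}$ cover $\partial U'$. Let $q$ be the product of the corresponding denominators. Let $K$ be the hull of $\ov D$ with respect to the regular functions on $X$. It is compact and misses $\partial U'$.

By the Oka--Weil theorem, every function holomorphic near $K$ is a uniform limit on $K$ of regular functions. Its modulus on $K$ is therefore bounded by its maximum on $\ov D$. Applying this to the function equal to $0$ in $U'$ and to $1$ outside $\ov{U'}$, we get $K\subset U'$. Applying it to $e^{\ell(\cdot,\bar\zeta)}$ and using (\ref{ell}) and (\ref{sep}), we get $K=\ov D$.
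\end{proof}

We fix such a $q$, taking $q=1$ if $\ov D$ is polynomially convex, and we shrink $U$ so that $U\subset X$.

\begin{Lemma}\label{poly}
For every neighborhood $W$ of $\ov D$ in $X$ there is a closed algebraic embedding $x\colon X\to\C^N$ with $x(\ov D)\subset\Delta$ and $x^{-1}(\ov{\Delta_3})\subset W$.
\end{Lemma}

\begin{proof}
Start with a small multiple $x^0$ of the embedding $(z,1/q)$. The set $(x^0)^{-1}(\ov{\Delta_3})\setminus W$ is compact. By Lemma~\ref{convex}, for each of its points there is a regular function of modulus less than $1$ on $\ov D$ and greater than $3$ near that point. Adjoin finitely many of these functions to $x^0$.
\end{proof}

\section{Hermitian squares on the complexification}

We identify $M$ with $\{(z,\bar z):z\in M\}$. Near this set $\M$ is a complex manifold of dimension $m:=2n-1$, in which $M$ is a real-analytic maximally totally real submanifold.

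\begin{Lemma}\label{kernel}
There is a neighborhood $\N$ of $M$ in $\M\cap(U\times U^\dagger)$ with the following property. Let $a$ be holomorphic on $U\times U^\dagger$ and positive on $M$, let $K\subset U$ be compact, and let $\eps>0$. Then there are finitely many holomorphic functions $f_i$ on $U$ such that
$$\Big|a(z,\eta)-\sum_i f_i(z)f_i^\dagger(\eta)\Big|<\eps\quad\text{on }\N\cap(K\times K^\dagger).$$
\end{Lemma}

It is important that $\N$ does not depend on $a$.

\begin{proof}
For points $s=(z,\eta)$ and $t=(z',\eta')$ of $\M\cap(U\times U^\dagger)$ put
$$\Phi(s,t):=\ell(z,\eta')+\ell(z',\eta).$$
Since $\ell$ vanishes on $\M$, we have $\Phi(s,s)=0$. For the same reason, the differential of $\Phi(s,\cdot)$ at $t=s$, which is the restriction of $d\ell$ to $T_s\M$, vanishes. For $s,t\in M$, the value $\Phi(s,t)=2\Re\ell(z,\bar z')$ is real and at most $-2c|z-z'|^2$.

Let $\sigma$ be a positive real-analytic density on $M$. Define
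$$P_k(z,\eta):=k^{m/2}\int_M e^{k\ell(z,\bar\zeta)}\,e^{k\ell(\zeta,\eta)}\,a(\zeta,\bar\zeta)\,d\sigma(\zeta).$$
The second exponential is $f^\dagger(\eta)$, where $f=e^{k\ell(\cdot,\bar\zeta)}$. So the Riemann sums of this integral have the form $\sum f_if_i^\dagger$, and they converge to $P_k$ uniformly on $K\times K^\dagger$. It suffices to prove that $P_k\to a$ uniformly on a neighborhood $\N$ independent of $a$.

By Laplace's method, $P_k(s)\to\gamma(s)a(s)$ for $s\in M$. Here $\gamma$ is a positive real-analytic function, namely a Gaussian integral determined by $\sigma$ and the Hessian of $\Phi(s,\cdot)$ at $s$. Replacing $\sigma$ with $\sigma/\gamma$, we may assume that $\gamma=1$.

We next bound $P_k$ at complex points. Near a given point of $M$, choose holomorphic coordinates on $\M$, centered at that point, in which $M=\R^m$. Then
$$\Phi(s,t)=-\sum B_{ij}(s,t)(t-s)_i(t-s)_j,$$
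where $B$ is holomorphic and $B(0,0)$ is real and positive definite. Choose $\delta>0$ so small that $\sigma$ extends holomorphically to $|t|\le4\delta$ and
$$\Re\Phi(s,t)\le-c_1|\Re(t-s)|^2+C_1|\Im(t-s)|^2,\qquad|s|,|t|\le4\delta,$$
with $c_1,C_1>0$. Let $\chi\colon\R^m\to[0,1]$ be smooth, equal to $1$ for $|\tau|\le2\delta$ and supported in $|\tau|<3\delta$.

Let $|\Re s|\le\delta$ and $|\Im s|\le\delta'$, where $0<\delta'<\delta$. By Stokes' theorem, we may replace the part $|\tau|\le3\delta$ of the domain of integration with the contour $t=\tau+i\chi(\tau)\Im s$. For $|\tau|\le2\delta$ we then have
$$\Re\Phi\le-c_1|\tau-\Re s|^2.$$
For $2\delta\le|\tau|\le3\delta$ we have $\Re\Phi\le-c_1\delta^2+C_1\delta'^2$, which is negative for small $\delta'$. On the rest of $M$, the function $\Re\Phi(s,\cdot)$ has a negative upper bound when $s$ is real. By continuity the same is true for all our $s$ if $\delta'$ is small. Hence $P_k(s)$ is bounded uniformly in $k$ and $s$. The numbers $\delta$ and $\delta'$ do not depend on $a$.

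Since $\R^m$ is a uniqueness set, Montel's theorem gives $P_k\to a$ locally uniformly on $\{|\Re s|<\delta,\ |\Im s|<\delta'\}$. We take for $\N$ a finite union of relatively compact open subsets of such sets that covers $M$.
\end{proof}

\begin{Lemma}\label{ext}
For every algebraic set $Y\subset\C^{2N}$ there is a constant $C_Y$ with the following property. If $p$ is a polynomial with $|p|\le\eps$ on $Y\cap\Delta_3$, where $\eps>0$, then some polynomial $\psi$ satisfies $\psi=p$ on $Y$ and $\|\psi\|\le C_Y\eps$.
\end{Lemma}

\begin{proof}
By Cartan's Theorem B, the restriction $\mathcal O(\Delta_3)\to\mathcal O(Y\cap\Delta_3)$ is a surjection of Fr\'echet spaces, hence an open map. So there is $G\in\mathcal O(\Delta_3)$ with $G=p$ on $Y\cap\Delta_3$ and $\sup_{\Delta_2}|G|\le C\eps$, where $C$ depends only on $Y$.

Let $p_1,\dots,p_l$ generate the ideal of all polynomials vanishing on $Y$. They also generate the analytic ideal sheaf of $Y$ \cite{Se}. By Theorem B again, $p-G=\sum h_ip_i$ with $h_i\in\mathcal O(\Delta_3)$. Let $\tilde h_i$ be Taylor polynomials of $h_i$ of high order, and put
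$$\psi:=p-\sum\tilde h_ip_i=G+\sum(h_i-\tilde h_i)p_i.$$
Then $\psi=p$ on $Y$ and $\|\psi\|\le(C+1)\eps$.
\end{proof}

\begin{Prop}\label{approx}
There is a closed algebraic embedding $x\colon X\to\C^N$ with $x(\ov D)\subset\Delta$ and with the following property. For every $\eps>0$ there are finitely many holomorphic polynomials $f_i$ and a real polynomial $\psi$ on $\C^N$ such that $\|\psi\|<\eps$ and
\begin{equation}\label{almost}
N-|x|^2-\sum|f_i|^2-\psi=0\quad\text{on }x(M).
\end{equation}
\end{Prop}

\begin{proof}
Condition (S) says that $\M\cap(\ov D\times\ov D^{\,\dagger})=M$. By compactness, $\ov D$ has a neighborhood $W\subset U$ with
$$\M\cap(W\times W^\dagger)\subset\N.$$
Choose $x$ for this $W$ by Lemma~\ref{poly}, and put $K=x^{-1}(\ov{\Delta_3})$. Let $Y\subset\C^{2N}$ be the image of $\M\cap(X\times X^\dagger)$ under $(x,x^\dagger)$. It is an algebraic set, and every point of $Y\cap\Delta_3$ is the image of a point of $\N\cap(K\times K^\dagger)$.

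The function $a=N-\sum x_j(z)x_j^\dagger(\eta)$ is positive on $M$, so Lemma~\ref{kernel} applies to it. By the Oka--Weil theorem, the resulting functions $f_i$ can be approximated uniformly on $K$ by polynomials in $x$. We thus find holomorphic polynomials $f_i$ on $\C^N$ for which
$$p(x,y):=N-\sum x_jy_j-\sum f_i(x)f_i^\dagger(y)$$
is as small as we please on $Y\cap\Delta_3$. Since $Y$ is fixed, Lemma~\ref{ext} gives a polynomial $\psi$ with $\psi=p$ on $Y$ and $\|\psi\|<\eps$. Replacing $\psi(x,\bar x)$ with its real part does not increase the norm and gives (\ref{almost}).
\end{proof}

\section{Construction of the embedding}\label{constr}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
Take $x$ from Proposition~\ref{approx}, and apply that proposition with $\eps=1/(2C_N)$. Let $s$ be the left side of (\ref{almost}). By Lemma~\ref{cone} and Proposition~\ref{absorb},
$$s+\tfrac12|x|^2=\Big(N-\sum|f_i|^2\Big)+\Big(-\psi-\tfrac12|x|^2\Big)\in\cone.$$
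Hence $s\in\cone$, and $s$ is strictly plurisuperharmonic in $\Delta$. The function $s\circ x$ is therefore strictly superharmonic near $\ov D$, and it vanishes on $M$. By the minimum principle and the Hopf lemma, it is positive in $D$ and has nonzero differential on $M$. Choose a neighborhood $W\subset x^{-1}(\Delta)$ of $\ov D$ such that $s\circ x<0$ on $W\setminus\ov D$.

Write $s=h-u^*A^{-1}u$ as in the definition of $\cone$, with $A$ of size $k$. Consider the real quadratic form
$$(t,y)\mapsto ht^2+2t\Re(y^*u)+y^*Ay,\qquad(t,y)\in\R\times\C^k\cong\R^{2k+1}.$$
The entries of its symmetric matrix are real pluriharmonic polynomials. So this matrix equals $\Im Z_0$ for a holomorphic polynomial map $Z_0\colon\C^N\to\Sym_{2k+1}$. On $\Delta$ we have $A>0$ and $\det\Im Z_0=s\,(\det A)^2$. It follows that on $W$ the matrix $\Im Z_0\circ x$ is positive definite exactly in $D$. On $M$ it is semidefinite of corank one, and its determinant has nonzero differential.

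It remains to exclude the points outside $W$. By Lemma~\ref{poly} there is a closed algebraic embedding $\xi=(\xi_1,\dots,\xi_l)$ of $X$ with $\ov D\subset\xi^{-1}(\Delta)\subset W$. Put
$$Z_j:=i\begin{pmatrix}1+\xi_j&-i\xi_j\\-i\xi_j&1-\xi_j\end{pmatrix},\qquad j=1,\dots,l.$$
The matrix $\Im Z_j$ has trace $2$ and determinant $1-|\xi_j|^2$. So it is positive definite exactly where $|\xi_j|<1$. The block diagonal map
$$Z:=\operatorname{diag}(Z_0\circ x,Z_1,\dots,Z_l)$$
is a closed algebraic embedding of $X$, and it satisfies property (1). It also satisfies (2), because $\det\Im Z$ is a defining function of $\partial\HH_g$ at the points of corank one.
\end{proof}

\section{Reflection of linear relations}

In this section $D$ is defined by a nonsingular polynomial $r$. Since $n\ge2$, any two hypersurfaces in $\PP^n\times\PP^n$ meet, so $r$ is irreducible. Let $\pi_1$ and $\pi_2$ be the projections of $\M$ to the $z$-space and the $\eta$-space. The fibers of $\pi_1$ are compact and connected. Hence $\M_D:=\pi_1^{-1}(D)$ is a connected complex manifold.

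We use two classical theorems. The first is due to Barth \cite{B} and Rossi \cite{R}: a function meromorphic in a connected neighborhood of a connected positive-dimensional subvariety of $\PP^n$ is rational. The second is the boundary uniqueness theorem \cite{P}. It concerns a function holomorphic in a domain and continuous up to a smooth piece of the boundary. If such a function vanishes on a submanifold of this piece that is generic (in the CR sense), then it vanishes identically.

\begin{Lemma}\label{subm}
For all $z$ outside a proper algebraic subset, $\pi_2$ is a submersion at every point of $\pi_1^{-1}(z)$.
\end{Lemma}

\begin{proof}
The critical set of $\pi_2$ is given on $\M$ by $\partial_zr=0$. If the statement fails, this set has an irreducible component $\Sigma$ of dimension at least $n$. Put $V=\pi_2(\Sigma)$ and $k=\dim V$. Take a general point $(z,\eta)$ of $\Sigma$, and let $\Sigma_\eta\subset\PP^n$ be the component through $z$ of the fiber of $\Sigma$ over $\eta$. Then $\dim\Sigma_\eta\ge n-k$.

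Both $r$ and $\partial_zr$ vanish on $\Sigma$. So $\partial_\eta r$ annihilates $T_\eta V$ at the points of $\Sigma_\eta$ near $z$, and hence at all points of $\Sigma_\eta$. The remaining $n-k$ components of $\partial_\eta r(\cdot,\eta)$ are forms of degree $d>0$. They have a common zero on the projective variety $\Sigma_\eta$. This is a critical point of $r$ on $\M$, a contradiction.
\end{proof}

The polynomial vector fields
$$L_{jk}:=r_{z_j}(z,\eta)\frac{\partial}{\partial z_k}-r_{z_k}(z,\eta)\frac{\partial}{\partial z_j}$$
are tangent to $\M$. On a dense open subset of $\M$ they span the tangent spaces to the fibers of $\pi_2$.

\begin{Lemma}\label{rat}
A meromorphic function $G$ on $\M_D$ annihilated by all $L_{jk}$ is a rational function of $\eta$.
\end{Lemma}

\begin{proof}
Choose $z_0\in D$ as in Lemma~\ref{subm}, and write $\pi_1^{-1}(z_0)=\{z_0\}\times Q$. For each $\eta\in Q$, the germ of $G$ at $(z_0,\eta)$ is the pullback under $\pi_2$ of a unique meromorphic germ at $\eta$. These germs fit together to a meromorphic function in a neighborhood of $Q$. It is rational by the theorem of Barth and Rossi. Since $\M_D$ is connected, its pullback equals $G$ everywhere.
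\end{proof}

\begin{Prop}\label{refl}
Let $\langle\cdot,\cdot\rangle$ be a Hermitian form of any signature on $\C^\nu$, linear in the first argument. Let $a\colon D\to\C^\nu$ be holomorphic and not identically zero. Suppose that $a$ extends smoothly to a nonempty open piece $M_0\subset M$ and that $\langle a,a\rangle=0$ on $M_0$. Then
$$a=c_1e_1+\dots+c_ke_k,$$
where the $c_i$ are meromorphic functions on $D$ and the $e_i\colon\C^n\to\C^\nu$ are polynomial maps, linearly independent over $\C(z)$, such that
\begin{equation}\label{orth}
\langle e_i(z),e_j(w)\rangle=0\quad\text{for all $i,j$, all $w\in\C^n$ and all $z\in Q_w$.}
\end{equation}
\end{Prop}

\begin{proof}
{\bf Step 1.} Let $L^I$ run over all products of the fields $L_{jk}$, including the empty product. The vectors $L^Ia$ are polynomial in $\eta$, hence meromorphic on $\M_D$. Let $E$ be their span over the field of meromorphic functions on $\M_D$. It is invariant under every $L_{jk}$.

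Take the basis of $E$ in reduced echelon form. A derivative $L_{jk}b$ of a basis vector $b$ lies in $E$ and has zeros in all pivot positions, so it vanishes. By Lemma~\ref{rat}, the basis vectors are rational in $\eta$. Clearing denominators, we get a polynomial basis $b_1(\eta),\dots,b_l(\eta)$ of $E$. Put $B=b_1\wedge\dots\wedge b_l$. Since $a\in E$,
\begin{equation}\label{wedge}
a(z)\wedge B(\eta)=0\quad\text{on }\M_D.
\end{equation}

{\bf Step 2.} For $\eta=\bar z$, the $L_{jk}$ are $(1,0)$-fields tangent to $M$. Applying them to $\langle a,a\rangle=0$ gives
$$\langle(L^Ia)(z,\bar z),a(z)\rangle=0,\qquad z\in M_0.$$
Choose a basis of $E$ among the vectors $L^Ia$, and let $\Lambda$ be its exterior product. Then $\Lambda$ is proportional to $B$ on $\M_D$, and it is continuous up to $M_0$. The set $M_0$ is a generic submanifold of $\M$ lying in the smooth part of the boundary of $\M_D$. By boundary uniqueness, $\Lambda$ and $B$ are both nonzero on a dense subset of $M_0$.

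At the points of this subset, $\Lambda$ and $B$ are proportional by continuity. So the $b_i(\bar z)$ lie in the span of the $(L^Ia)(z,\bar z)$. Hence the holomorphic functions $\langle a(z),b_i(\bar z)\rangle$ vanish on $M_0$, and therefore
\begin{equation}\label{perp}
\langle a(z),b_i(\bar z)\rangle=0,\qquad z\in D.
\end{equation}

{\bf Step 3.} Consider all linear relations with coefficients in $\C(z)$ satisfied by the components of $a$. Let $e_1,\dots,e_k$ be a polynomial basis of the space of their common solutions in $\C(z)^\nu$. By linear algebra, $a=\sum c_ie_i$ with meromorphic $c_i$. The relations (\ref{perp}) have polynomial coefficients, so
\begin{equation}\label{perp2}
\langle e_j(w),b_i(\bar w)\rangle=0,\qquad w\in\C^n.
\end{equation}

Fix a monomial order and divide $B$ by $r$ in $\C(z)[\eta]$. The remainder has the form $\sum B_\beta(z)\eta^\beta$, where no $\eta^\beta$ is divisible by the leading monomial of $r$. For general $z\in D$ the polynomial $r(z,\cdot)$ is squarefree and has the same leading monomial. By (\ref{wedge}) it divides $\sum a(z)\wedge B_\beta(z)\,\eta^\beta$. Hence $a\wedge B_\beta=0$ for all $\beta$.

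These are again linear relations over $\C(z)$, so $e_i\wedge B_\beta=0$. It follows that $e_i(z)\wedge B(\eta)=0$ on $\M$. Thus, if $z\in Q_w$ and $B(\bar w)\ne0$, then $e_i(z)$ lies in the span of $b_1(\bar w),\dots,b_l(\bar w)$. By (\ref{perp2}), the identity (\ref{orth}) holds for such $z$ and $w$. Since $\M$ is irreducible, it holds in general.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{conv}}]
The reciprocal of the Bergman kernel of $\Omega$ is a Hermitian polynomial $h(x,\bar y)$. It has no zeros for $x,y\in\Omega$, and $h(x,\bar x)=0$ for $x\in\partial\Omega$ (see \cite{Lo}). Write $h(x,\bar y)=\langle\mu(x),\mu(y)\rangle$, where $\mu$ is a vector of monomials and $\langle\cdot,\cdot\rangle$ is a Hermitian form.

Apply Proposition~\ref{refl} to $a=\mu\circ F$. For $z,w\in D$ with $z\in Q_w$ it gives
$$h\big(F(z),\ov{F(w)}\big)=\langle a(z),a(w)\rangle=0,$$
provided $z$ and $w$ avoid the polar sets of the $c_i$. Both projections of $\M$ are submersions on a dense open set. So if some $Q_w$ with $w\in D$ met $D$, there would be a pair $(z,w)$ avoiding these polar sets. This contradicts $F(D)\subset\Omega$.
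\end{proof}

\section{Generic domains and examples}

\begin{proof}[Proof of Corollary~{\rm\ref{gen}}]
By Theorem~\ref{main} and the Cayley transform, (a) implies (b) and (b) implies (c). Property (a) is open. Indeed, Lemma~\ref{est} excludes zeros of $r(z,\bar w)$ with $0<|z-w|\le\delta$ for all nearby pairs, and zeros with $|z-w|\ge\delta$ are excluded by compactness.

Let $\mathcal R\subset\mathcal D_d$ be the set of pairs for which $r(z,\bar w)=0$ for some $z,w\in D$. It is open by Hurwitz's theorem, since $r(\cdot,\bar w)\not\equiv0$ for $w\in D$. The pairs in $\mathcal R$ with $r$ nonsingular of degree $d$ form a dense open subset $\mathcal R'\subset\mathcal R$. On $\mathcal R'$ property (c) fails, by Theorem~\ref{conv}.

It remains to show that every pair violating (a) lies in the closure of $\mathcal R$. For such a pair, $r(z_0,\bar w_0)=0$ with distinct $z_0,w_0\in\ov D$. Choose an affine holomorphic function $\lambda$ with $\lambda(z_0)=0$ and $\lambda(w_0)=1$, and put
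$$r_\eps:=r+\eps\big(|\lambda|^2+|1-\lambda|^2\big).$$
For small $\eps>0$, the domain defined by $r_\eps$ contains $\ov D$, and $r_\eps(z_0,\bar w_0)=0$. So these pairs belong to $\mathcal R$.
\end{proof}

\begin{Example}\label{noball}
Fix a small $\eps>0$. Let $r$ be a nonsingular polynomial with $d=2$, sufficiently close to
$$1-|z|^2+\eps|z|^4,$$
and let $D$ be the strictly convex domain near the unit ball that it defines. The ball satisfies (S), and (S) is an open condition. So $D$ is the preimage of some $\HH_g$ under a polynomial embedding.

We claim that no holomorphic map $F$ from $D$ into a ball extends smoothly to an open piece $M_0\subset M$ and sends it into the sphere. Suppose that $F$ is such a map. Apply Proposition~\ref{refl} to $a=(1,F)$ and the form $|a_0|^2-|a'|^2$. At a general point of $M$ the vectors $e_i$ are independent and span an isotropic subspace. Hence $k=1$. Write $e=e_1$ and choose $p\in M_0$ at which the first component of $e$ is nonzero. Then $F$ is holomorphic near $p$, and the Hopf lemma gives $\langle e,e\rangle<0$ at all points near $p$ outside $\ov D$.

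Let $V$ be the irreducible component of $Q_p$ through $p$. By (S), the points of $V\setminus\{p\}$ near $p$ lie outside $\ov D$, so $r(z,\bar z)<0$ there. On the other hand, $V$ is unbounded and $r(z,\bar z)>0$ near infinity. So the zero set of $r(z,\bar z)$ separates $V$, and it cannot lie in a proper subvariety of $V$. At each point $z$ of this zero set, (\ref{orth}) shows that $e(z)$ and $e(p)$ are isotropic and orthogonal, hence proportional. Therefore $e\wedge e(p)=0$ on all of $V$. This gives $\langle e,e\rangle=0$ on $V$, a contradiction.
\end{Example}

\begin{Example}\label{nosym}
Let $T_m$ be the Chebyshev polynomial of degree $m\equiv2\pmod4$, and put
$$r_m:=1-|z|^2+e^{-\sqrt m}\,T_m\big(\tfrac12\Re z_1\big).$$
On $[-1,1]$ we have $|T_m^{(j)}|\le m^{2j}$. So for large $m$, the polynomial $r_m$ defines a strictly convex domain $D_m$, and these domains converge smoothly to the unit ball. For $z=(it,0,\dots,0)$ and $w=-z$ with $0\le t\le\frac12$,
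$$r_m(z,\bar w)=1+t^2-e^{-\sqrt m}\cosh\big(m\operatorname{arsinh}(t/2)\big).$$
For large $m$ this is positive at $t=0$ and negative at $t=\frac12$. Thus $Q_w$ meets $D_m$ for some $w\in D_m$. The same is true after a small perturbation making $r_m$ nonsingular. By Theorem~\ref{conv}, the perturbed domain has no proper holomorphic map into any bounded symmetric domain that is smooth near even one boundary point.
\end{Example}

\end{document}
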